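\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{itheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\newtheorem*{notation}{Notation}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\FF}{{\mathbb F}}
\title{Hypersurfaces of large degree attaining\\
the Weil--Deligne bound over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Homma and Kim determined the surfaces in $\PP^3$ over $\FF_q$ that attain
their elementary bound. Below degree $\sqrt q+1$, the Weil--Deligne bound is
the sharper one. We determine the nonsingular hypersurfaces of dimension
$n\ge2$ and degree $d\ge q^{1/2-c}$ that attain it, where $c=c(n)>0$ and $q$
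is large. They are the quotients of the Hermitian hypersurface by unitary
reflection groups with equal degrees. Every other nonsingular hypersurface in
this range has at most about half as many points. In fact the ratio of the
number of points to the bound is always within $q^{-c}$ of one of
$1,\frac12,\frac13,\dots,0$, and it is at most $q^{-c}$ if $q$ is not a
square.
\end{abstract}

\section{Introduction}
Let $X$ be a nonsingular hypersurface of degree $d$ in $\PP^{n+1}$ over
$\FF_q$, with $N_q(X)$ rational points. By Deligne
\cite[Th\'eor\`eme 8.1]{del},
\begin{equation}\label{WD}
N_q(X)\le W:=1+q+\dots+q^n+\frac{(d-1)^{n+2}+(-1)^n(d-1)}{d}\,q^{n/2}.
\end{equation}
For surfaces, Homma and Kim proved the elementary bound $(d-1)q^2+dq+1$
\cite{hk1} and found all cases of equality \cite{hk2}. Their bound is weaker
than (\ref{WD}) exactly when $2<d<\sqrt q+1$. The purpose of this paper is to
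find all cases of equality, and of near equality, in (\ref{WD}) for large
degrees, in every dimension $n\ge2$ and every characteristic.

Suppose that $q=r^2$ and $r+1=md$. The irreducible complex reflection groups
of rank $2$ with degrees $(m,m)$ are, in the notation of \cite{st},
\begin{equation}\label{groups}
G(m,2,2)\ \ (m\ge4\text{ even}),\quad G_7\ \ (m=12),\quad
G_{11}\ \ (m=24),\quad G_{19}\ \ (m=60).
\end{equation}
They are of dihedral, tetrahedral, octahedral and icosahedral type. Such a
group $G$ can be realized in the unitary group $U_2(r)$ (Lemma~\ref{realize}).
If $f,g\in\FF_q[u,v]$ are its basic invariants, we define a binary form $B_G$
of degree $d$ by $B_G(f,g)=u^{r+1}+v^{r+1}$. In the dihedral case one can take
the Dickson polynomial $B_G=D_d(x_0,x_1^2)$.

\begin{itheorem}\label{main1}
For each $n\ge2$ there are constants $c>0$ and $q_0$ with the following
property. Let $q\ge q_0$, and let $X\subset\PP^{n+1}$ be a nonsingular
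hypersurface over $\FF_q$ of degree $d\ge q^{1/2-c}$. Then the following are
equivalent.
\begin{enumerate}[{\rm (i)}]
\item $N_q(X)=W$.
\item $N_q(X)>(\frac12+q^{-c})W$.
\item The number $q$ is a square, $m=(\sqrt q+1)/d$ is an integer, and $X$ is
projectively equivalent over $\FF_q$ to
\begin{equation}\label{list}
B_1(x_0,x_1)+\dots+B_s(x_{2s-2},x_{2s-1})+x_{2s}^d+\dots+x_{n+1}^d=0,
\end{equation}
where $0\le2s\le n+2$ and each $B_i$ is the form $B_G$ of a group in
{\rm (\ref{groups})}.
\end{enumerate}
The number $s$ and the groups, up to order, are determined by $X$.
\end{itheorem}

\begin{itheorem}\label{main2}
Under the same assumptions, either $N_q(X)\le q^{-c}W$, or $q$ is a square and
\[
\left|\frac{N_q(X)}{W}-\frac1\delta\right|\le q^{-c}
\]
for a positive integer $\delta$. Each $1/\delta$ is a limit of such ratios as
$q\to\infty$. In particular the constant $\frac12$ in
Theorem~{\rm\ref{main1}} cannot be lowered.
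\end{itheorem}

Thus, in this range, the number of surfaces of degree $(\sqrt q+1)/m$
attaining (\ref{WD}) is one if $m$ is odd or $m=2$, six if $m=12,24,60$, and
three otherwise. They are unirational, because the Hermitian surface is
\cite{sk}. We have not computed $c$. A restriction of this shape is necessary,
since $N_q(X)/W\to1$ for all $X$ of degree $o(q^{n/(2n+2)})$.

For $n\ge2$, equality in (\ref{WD}) has been characterized for diagonal
equations by Oliveira \cite{oli}, and in degree $\sqrt q+1$ and even dimension
by Homma and Kim \cite{hk3,hk4}; see also \cite{tir}. For surfaces over prime
fields there are the bounds of Voloch and of Aubry and Voloch \cite{av}, which
have the same order as $W$ when $d$ has the order of $\sqrt q$.

Much more is known for curves. The plane maximal curves of degree $\sqrt q+1$
and $(\sqrt q+1)/2$ were determined in \cite{rs,chkt}, and the dihedral form
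occurs in the maximal curves of \cite{abs}. Recently Ma and Wang \cite{mw}
proved that maximal curves of genus above roughly $q^{5/6}/2$ are Galois
quotients of the Hermitian curve. These characterizations start from a linear
equivalence supplied by the Jacobian of a maximal curve. No substitute for it
is known when $n\ge2$, and we use only the approximate number of points.

In Section~\ref{hull} we show that the points $(x,x^{\sqrt q})$, $x\in X$, lie
on a hypersurface $Z\subset\PP^{n+1}\times\PP^{n+1}$ of small degree. This
uses ideas of Stepanov, St\"ohr--Voloch \cite{sv} and Garcia--Voloch
\cite{gv}. In Section~\ref{ratios} we identify $\delta$ with the degree of a
Gauss map of $Z$. When $\delta=1$, we show in Section~\ref{linear} that $Z$ is
covered by the incidence variety of points and hyperplanes, and
Section~\ref{unique} finishes the classification. The fibres of $Z$ play the
role of the Segre varieties of a real hypersurface in complex analysis. The
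outline of the last two sections is parallel to a part of \cite{mw}, where
osculating curves are recovered from their tangent directions and realized as
images of lines, and the Hermitian equation is found as a bilinear factor.

\begin{notation}
The characteristic is $p$, the algebraic closure of $\FF_q$ is $k$, and
$\PP=\PP^{n+1}$. The equation of $X$ is $F=0$, and
$F_i=\partial F/\partial x_i$. We put $S=k[x_0,\dots,x_{n+1}]/(F)$, which is a
normal domain, and $N=N_q(X)$. Affine coordinates are obtained by putting
$x_0=1$. For a power $r$ of $p$, we write $x^r=(x_0^r,\dots,x_{n+1}^r)$, and
the superscript $(r)$ raises the coefficients of a polynomial or a map to the
$r$-th power. Finally $h=\sum u_i^{r+1}$.
\end{notation}

\section{Preliminaries}
\subsection{Counting points}
\begin{lemma}\label{count}
\begin{enumerate}[{\rm (i)}]
\item We have $N\le d(q+1)^n$. If $0\ne G\in S$ is homogeneous of degree $e$,
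then $\sum_{P\in X(\FF_q)}\operatorname{ord}_PG\le ed(q+1)^{n-1}$.
\item Let $q=rr'$. A subvariety of $\PP\times\PP$ of pure dimension $j$ and
degree $\Delta$ contains at most $\Delta\max(r,r')^j$ points $(x,x^r)$ with
$x\in\PP(\FF_q)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The finite set $\PP(\FF_q)$ is cut out by forms of degree $q+1$. The set of
points $(x,x^r)$ in (ii) is defined by $y=x^r$, $x=y^{r'}$, hence by forms of
degree $\max(r,r')$ in each group of variables. Intersect with general members
of these linear systems and apply B\'ezout's theorem.
\end{proof}

We also use the following form of the Lang--Weil estimate
\cite[Theorem 5.2]{cm}. For an absolutely irreducible hypersurface $V$ of
degree $e$ in ${\mathbb A}^{j+1}$ over $\FF_r$,
\begin{equation}\label{LW}
|N_r(V)-r^j|\le(e-1)(e-2)r^{j-1/2}+5e^{13/3}r^{j-1}.
\end{equation}

\subsection{Functions on a nonsingular hypersurface}
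Suppose $F_{n+1}\ne0$, and let $D^\nu$ be the Hasse derivatives of $k(X)$ with
respect to the affine coordinates $x_1,\dots,x_n$. Implicit differentiation
shows that, for a polynomial $G$ of degree $\le a$,
\begin{equation}\label{taylor}
F_{n+1}^{2|\nu|}D^\nu G\ \text{ is a polynomial of degree }
\le a-|\nu|+2|\nu|(d-1).
\end{equation}
The next lemma is classical for plane curves.

\begin{lemma}\label{noether}
If the polar divisor of $f\in k(X)$ has degree $\Delta\le d^2/(4n(n+1))$, then
$f$ is a quotient of forms of degree at most $2\Delta/d$.
\end{lemma}
\begin{proof}
We may assume that $f$ is not a $p$-th power. After a M\"obius transformation
its polar divisor is reduced. It then imposes at most
$\Delta\binom{b+n-1}{n-1}$ conditions on forms of degree $b$ \cite{cha}. For
$b=\lfloor d/2\rfloor$ this is less than $\binom{b+n+1}{n+1}$, so a nonzero
form $B$ of degree $b$ vanishes on it, and $Bf\in S$. Cancelling common
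factors, we have $f=A/B$ with coprime forms of some degree $b\le d/2$. On a
general plane section of $X$, the common zeros of $A$ and $B$ have degree at
most $b^2$. Hence $\Delta\ge bd-b^2\ge bd/2$.
\end{proof}

\begin{lemma}\label{gauss}
Suppose that the hyperplane $x_0=0$ is not tangent to $X$. For a bihomogeneous
polynomial $R(x;\omega_1,\dots,\omega_{n+1})$, put
$R_X=R(x;F_1,\dots,F_{n+1})\in S$.
\begin{enumerate}[{\rm (i)}]
\item If $R\ne0$ and $\deg_xR<d-1$, then $R_X\ne0$.
\item Let $R,R'$ be coprime, of total degrees at most $e$, where $2e^2<d-1$.
If $R_X$ divides $R'_X$, then $R$ does not involve $\omega$.
\end{enumerate}
\end{lemma}
\begin{proof}
The forms $F_1,\dots,F_{n+1}$ have no common zero on $X$, so they are a
regular sequence in $S$. If $R_X=0$, the coefficients of $R$ lie in the ideal
they generate \cite[Theorem 16.2]{mat}. This proves (i).

Suppose that $R$ involves $\omega$ in (ii). After a linear change of the
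$\omega_i$ and the $F_i$, a pure power of $\omega_{n+1}$ occurs in $R$. For
$a=(a_1,\dots,a_n)$, let $T(x;a)$ be the resultant of the binary forms
$R(x;sa,s')$ and $R'(x;sa,s')$ in $s,s'$. Then $T\ne0$ and $\deg_xT\le2e^2$.
By (i) there is $P\in X$ such that $a=(F_1(P),\dots,F_n(P))$, $T(P;a)$ and
$R_X(P)$ are nonzero.

The condition that $(F_1,\dots,F_n)$ be proportional to this $a$ consists of
$n-1$ equations, so it holds on an irreducible curve in $X$ through $P$. On
its normalization, $(F_1,\dots,F_{n+1})=(sa,s')$ for sections $s,s'$ of
${\mathcal O}(d-1)$ without common zero. Hence the common part of the divisors
of $R_X$ and $R'_X$ is bounded by the divisor of $T(x;a)$. As $R_X$ divides
$R'_X$, we get $d-1\le2e^2$, a contradiction.
\end{proof}

\subsection{Sequences of hypersurfaces}
We shall prove the theorems by examining a sequence of supposed
counterexamples. Sections \ref{hull}--\ref{unique} take place in the following
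situation.

\begin{setting}\label{setting}
The dimension $n\ge2$ is fixed, and $(q,X)$ runs through a sequence with
$q\to\infty$, where $X\subset\PP$ is a nonsingular hypersurface over $\FF_q$
with
\[
d=q^{1/2+o(1)},\qquad N\ge q^{n+1/2-o(1)}.
\]
The characteristic may vary. All assertions refer to sufficiently late terms.
\end{setting}

\begin{definition}
A quantity is \emph{small} if it is at most $q^{o(1)}$. A polynomial or a
variety is small if its degree is. A rational function or map is small if it
can be written with small polynomials. We write $A\approx B$ if
$T\cdot(A/B-1)\to0$ for every small $T\ge1$.
\end{definition}

For example $W\approx d^{n+1}q^{n/2}$. By B\'ezout's theorem, the image of a
small variety under a small map between spaces of bounded dimension is small.
Hence boundedly many small functions on a small variety satisfy a small
relation if they are algebraically dependent. In particular, the inverse of a
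small birational map between small varieties is small.

\section{Examples}
In this section $q=r^2$. The stabilizer of $h$ in $GL_j(k)$ is
$U_j(r)\subset GL_j(\FF_q)$. By Lang's theorem, every form ${}^tuAu^r$ with
$A$ invertible becomes $h$ after a linear change of variables over $k$.
Representations over $k$ of a group of order prime to $p$ correspond to
complex ones by lifting. This correspondence preserves irreducibility,
reflections and the degrees of invariants.

\begin{lemma}\label{realize}
If $m$ divides $r+1$, each group in {\rm(\ref{groups})} is realized as a
reflection subgroup of $U_2(r)$, uniquely up to conjugacy.
\end{lemma}
\begin{proof}
The order $m^2$ is prime to $p$, so the reflection representation has a
reduction $\sigma$ over $k$. Every eigenvalue $\zeta$ of a group element
satisfies $\zeta^m=1$, because some basic invariant is nonzero at the
eigenvector. Thus $\zeta^r=\zeta^{-1}$, and $\sigma^{(r)}$ is isomorphic to
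the dual of $\sigma$. So the group preserves a form ${}^tuAu^r$ with $A$
invertible, which gives existence. This form is unique up to a scalar by
Schur's lemma. Hence a matrix conjugating two realizations can be scaled to
lie in $U_2(r)$.
\end{proof}

\begin{proposition}\label{maximal}
The hypersurfaces {\rm(\ref{list})} are nonsingular and attain
{\rm(\ref{WD})}.
\end{proposition}
\begin{proof}
The basic invariants of the $s$ groups, together with
$u_{2s}^m,\dots,u_{n+1}^m$, define a finite morphism $\pi:\PP^{n+1}\to\PP$
over $\FF_q$ with $F\circ\pi=h$. By the chain rule, a singular point of $X$
would give one of $H=\{h=0\}$, so there is none. The Hermitian hypersurface
$H$ attains (\ref{WD}) by the count in \cite{bc}, which means that all
Frobenius eigenvalues on its middle $\ell$-adic cohomology are $(-r)^n$. Since
$H\to X$ is finite and surjective, the cohomology of $X$ injects into that of
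$H$.
\end{proof}

\begin{proposition}\label{limits}
For each $\delta\ge2$ there are nonsingular hypersurfaces of degree $r+1$ with
$r\to\infty$ and $N/W\to1/\delta$.
\end{proposition}
\begin{proof}
Take a large prime $r$ with $r+1=\delta e$. A multiple root of $1+aw+w^\delta$
satisfies $(\delta-1)w^\delta=1$ and determines $a$, so this polynomial is
squarefree for some $a\in\FF_r^*$. Then
$B=x_0^{r+1}+a(x_0^{\delta-1}x_1)^e+x_1^{r+1}$ is squarefree, and
\[
B(x_0,x_1)+x_2^{r+1}+\dots+x_{n+1}^{r+1}=0
\]
is nonsingular. For $x_0,x_1\in\FF_q^*$, we have $B\in\FF_r$ if and only if
$x_1/x_0$ is a $\delta$-th power. Each of these $(q-1)^2/\delta$ pairs extends
to $r^{2n-1}(1+O(1/r))$ solutions, and the other pairs in $(\FF_q^*)^2$ to
none. Hence $N\sim r^{2n+1}/\delta$, while $W\sim r^{2n+1}$.
\end{proof}

\section{A relation of small degree}\label{hull}
\begin{proposition}\label{relation}
Under Setting~{\rm\ref{setting}}, there are a power $r=q^{1/2+o(1)}$ of $p$
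and a small bihomogeneous form $\Phi(x,y)\ne0$ with $\Phi(x,x^r)=0$ on $X$.
\end{proposition}
\begin{proof}
Number the coordinates so that $F_{n+1}\ne0$. The integers
$\Lambda=\lceil3d(q+1)^n/N\rceil$ and $a=(n+2)!\,\Lambda^n$ are small.
Vanishing to order $\Lambda a$ at a point of $X$ imposes at most
$(\Lambda a)^n<\binom{a+n+1}{n+1}$ conditions on forms of degree $a$. By
(\ref{taylor}) and Cramer's rule, there is a form $\Psi(x';x)$ of bidegree
$(a,b)$ with $b\le q^{1/2+o(1)}$, nonzero on $X\times X$, whose order $\mu$
along the diagonal is at least $\Lambda a$. Its leading term along the
diagonal is a nonzero section $\lambda$ of
$(\operatorname{Sym}^\mu\Omega_X)(a+b)$.

At a point $P\in X(\FF_q)$, the form $\Psi(x^q;x)$ vanishes on $X$ to order at
least $\mu$, and its term of order $\mu$ is $\pm\lambda(P)$. Since
$\mu N>(aq+b)d(q+1)^{n-1}$, this form is zero on $X$ by Lemma~\ref{count}.
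Therefore $\lambda$ vanishes at every rational point. Evaluate $\lambda$ on a
general linear combination of the vector fields
$F_i\partial_j-F_j\partial_i$. We obtain a nonzero element of $S$ of degree
$a+b+\mu(d-2)$ that vanishes on $X(\FF_q)$. Lemma~\ref{count} now gives
\[
\mu\ge q^{1/2-o(1)}.
\]

Let $K=k(X)$, and let $\eta\in X(K)$ be the generic point. The order of a form
over $K$ will mean the order at $\eta$ of its restriction to $X_K$. Some
irreducible factor $\Psi_1$ of $\Psi(x';\eta)$ has order $s\ge\mu/a$. Since
$s\le ad$, we have $s=q^{1/2+o(1)}$. Every form of degree $\le a$ and order
$>a^2$ is divisible by $\Psi_1$, by B\'ezout's theorem on a general plane
through $\eta$. So $\Psi_1$ spans the forms of its degree that have order
$>a^2$.

Write $\Psi_1=\sum c_\beta x'^\beta$ with one coefficient equal to $1$. By
(\ref{taylor}) and Cramer's rule again, the polar divisors of the $c_\beta$
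have degree at most $d^2q^{o(1)}$. Applying $D^\nu$ to the coefficients lowers
the order by at most $|\nu|$. For $0<|\nu|<s-a^2$ the result is thus a
multiple of $\Psi_1$, and it is zero because the coefficient $1$ is killed.
Hence $c_\beta=f_\beta^r$ with $f_\beta\in K$, where $r$ is the least power of
$p$ with $r\ge s-a^2$.

We have $\sum f_\beta^rx^\beta=0$ on $X$. On $X_K$ it follows that
$\Psi_1=\sum(f_\beta(\eta)-f_\beta(x'))^rx'^\beta$, so $s\ge r$ and
$r=q^{1/2+o(1)}$. The polar divisors of the $f_\beta$ therefore have degree at
most $dq^{o(1)}$. By Lemma~\ref{noether} the $f_\beta$ are small, with a
common bound. Clearing denominators in $\sum f_\beta^{(r)}(y)x^\beta$ gives
$\Phi$.
\end{proof}

\begin{proposition}\label{Z}
Under Setting~{\rm\ref{setting}}, $q$ is a square. Put $r=\sqrt q$ and
$\Gamma=\{(x,x^r)\mid x\in X\}$. There is a small irreducible hypersurface
$Z=\{\Phi=0\}\subset\PP\times\PP$ containing $\Gamma$, with the following
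properties.
\begin{enumerate}[{\rm (i)}]
\item A small form that is nonzero on $Z$ vanishes at no more than
$q^{n+o(1)}$ points $(x,x^r)\in Z$ with $x\in\PP(\FF_q)$. In particular it is
nonzero on $\Gamma$.
\item $\Phi^{(r)}(y,x)=\Phi(x,y)$. In particular $\Phi$ has bidegree $(M,M)$
for some $M$.
\item The generic fibres of both projections of $Z$ are geometrically
integral.
\end{enumerate}
\end{proposition}
\begin{proof}
Begin with any $r$ and $\Phi$ as in Proposition~\ref{relation}, with $\Phi$
irreducible of bidegree $(a,b)$. Put $r'=q/r$. Then (i) holds by
Lemma~\ref{count}.

Suppose $r'=sr$ with $s\ge1$. For rational $x$ and $y=x^r$ we have
$\Phi(x,y)^{r'}=\Phi^{(r')}(y^s,x)$. The form on the right is small, so it is
divisible by $\Phi$, by (i). Its zero set is irreducible, being homeomorphic
to $Z$. Hence it is a constant multiple of some $\Phi^j$. Comparing bidegrees
gives $(b,sa)=j(a,b)$, so $s=j^2$ and $q=(jr)^2$. The small form
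$\Phi^{(j)}(x^j,y)$ vanishes at $(x,x^{\sqrt q})$ for all $x\in X$. If instead
$r=sr'$, the same argument with $\Phi^{(r)}(y,x^s)$ gives $s=j^2$, and
$\Phi(x,y^j)$ vanishes at these points.

We may therefore start again with $r=\sqrt q$. Now $s=j=1$, and (ii) holds
after scaling $\Phi$. As $\Phi$ is not a $p$-th power, (ii) shows that both
$\partial_x\Phi$ and $\partial_y\Phi$ are nonzero, and they are nonzero on
$\Gamma$ by (i). So the generic fibres are geometrically reduced, and $Z$ is
nonsingular at the generic point of $\Gamma$.

Let $\Phi_1$ be the absolutely irreducible factor of $\Phi(x,\cdot)$ that
vanishes at the generic point of $Z$, made monic for a monomial order. Let $w$
be a coefficient of $\Phi_1$. Then $w\in k(Z)$, since no other factor vanishes
at that point. If $\varphi(x)$ is the leading coefficient of $\Phi(x,\cdot)$,
then $\varphi w$ is integral over $k[x]$ by Gauss's lemma, is homogeneous of
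degree $M$, and has at most $M$ conjugates. Its restriction to $\Gamma$ is
integral over $S$, so it is a form $A(x)$ of degree $M$. Substituting $A$ in
the minimal polynomial of $\varphi w$ gives a multiple of $F$ of degree at
most $M^2<d$, that is, zero. Hence $\varphi w=A$. Thus $\Phi_1$ is defined
over $k(x)$ and is the only factor. With (ii), this proves (iii).
\end{proof}

From now on $r=\sqrt q$, and $Z_y=\{x\mid\Phi(x,y)=0\}$. Write
\begin{equation}\label{factor}
\Phi(x,x^r)=F(x)F'(x).
\end{equation}
Then $\partial_x\Phi=F'\,\partial_xF$ on $\Gamma$, and so $F'$ is nonzero on
$X$.

\section{Possible ratios}\label{ratios}
\begin{proposition}\label{NM}
Under Setting~{\rm\ref{setting}}, $N\approx dq^n/M$.
\end{proposition}
\begin{proof}
We use affine coordinates. Let $\xi_1,\dots,\xi_{n+1}$ be general linear
coordinates over $k$ of a vector $\xi$. For the generic point $(x,y)$ of $Z$,
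consider the plane curve
\[
\Phi(x+\xi,y)=0,\qquad \xi_3=\dots=\xi_{n+1}=0.
\]
By Proposition~\ref{Z}(iii) and Bertini's theorem it is absolutely irreducible
of degree $M$, and $\Phi_{\xi_2}\ne0$ at the origin. So $\xi_2$ is a power
series in $\xi_1$ on this curve.

Let $A\ge2M$ be any small integer. The polynomials of degree $\le A$ in
$\xi_1,\xi_2$ span a space of dimension $>AM-M^2$ on the curve. By linear
algebra there is a small polynomial $\Psi(\xi_1,\xi_2;x,y)$, of degree $\le A$
in $\xi$, whose expansion on the curve is
\[
\lambda(x,y)\,\xi_1^\mu+\cdots,\qquad AM-M^2\le\mu\le AM,
\]
where $\lambda$ is a nonzero small function on $Z$.

Call $P\in\FF_q^{n+1}$ good if $(P,P^r)\in Z$ and both $\Phi_{\xi_2}$ and
$\lambda$ are nonzero there. Identify $\FF_q^{n+1}$ with $\FF_r^{2n+2}$. By
Proposition~\ref{Z}(ii), the condition $(P,P^r)\in Z$ defines a hypersurface
over $\FF_r$ which is linearly equivalent over $k$ to the affine part of $Z$.
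By (\ref{LW}) and Proposition~\ref{Z}(i), there are $r^{2n+1}(1+O(r^{-1/3}))$
good points.

Put $\xi=x^q-x$. On the hypersurface $FF'=0$ we have
$\Phi(x+\xi,x^r)=\Phi(x,x^r)^r=0$. At a good point this hypersurface is
nonsingular, and $\xi_1,\xi_3,\dots,\xi_{n+1}$ are local parameters on it
because $d\xi=-dx$. Hence the $n$ polynomials
\[
\Psi(\xi_1,\xi_2;x,x^r),\ \xi_3,\ \dots,\ \xi_{n+1}
\]
cut it in an isolated point of multiplicity $\mu$. Their degrees are at most
$Aq+rq^{o(1)},q,\dots,q$. By B\'ezout's theorem, the numbers of good points on
$F=0$ and on $F'=0$ are at most
\[
(1+\varepsilon)\frac{q^n}{M}\deg F\quad\text{and}\quad
(1+\varepsilon)\frac{q^n}{M}\deg F',\qquad
\varepsilon=O(M/A+r^{-1/3}).
\]
These bounds add up to $(1+\varepsilon)(r+1)r^{2n}$. So each is attained up to
an error $O((M/A+r^{-1/3})r^{2n+1})$. All but $q^{n+o(1)}$ rational points of
$X$ are good. As $Mr/d$ is small and $A$ is arbitrary, the assertion follows.
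\end{proof}

Consider the Gauss map of the family $\{Z_y\}$,
\[
\gamma:Z\dashrightarrow\PP(T^*\PP),\qquad(x,y)\mapsto(x,T_xZ_y),
\]
whose target is the variety of pointed hyperplanes. In the next proposition
and in Lemma~\ref{formal} we make a general change of coordinates
$x\mapsto Bx$, $y\mapsto B^{(r)}y$ over $k$, so that Lemma~\ref{gauss}
applies.

\begin{proposition}\label{deltaM}
The map $\gamma$ is dominant, and its degree $\delta$ satisfies
$\delta\approx M(d/r)^n$.
\end{proposition}
\begin{proof}
For a transcendence basis $t=(t_1,\dots,t_n)$ of $k(Z)$ over $k(x)$ consisting
of small functions, put
\[
\delta(t)=[k(Z):k(x,t)],\qquad D(t)=[k(X):k(t)].
\]
In $D(t)$ the functions are restricted to $\Gamma\cong X$, and we put $D(t)=0$
if they become dependent.

The functions $t_i=\Phi_{x_i}/\Phi_{x_{n+1}}$ restrict to $F_i/F_{n+1}$. By
Lemma~\ref{gauss}(i) they satisfy no small relation over $k(x)$, so they are a
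transcendence basis and $\gamma$ is dominant. For this basis
$\delta(t)=\delta$ and $D(t)=d(d-1)^n$. For the basis $(y_1,\dots,y_n)$ the
two numbers are $M$ and $dr^n$. One passes from the first basis to the second
by at most $n$ exchanges of one element. So it suffices to show that
\begin{equation}\label{exchange}
D(s)/D(t)\approx\delta(s)/\delta(t)
\end{equation}
when $t=(\alpha,t')$, $s=(\beta,t')$ and $D(t)=q^{(n+1)/2+o(1)}$. This is a
version of the classical quasi-equivalence of heights on a curve.

Put $E=k(x,t')$. Let $R$ be the irreducible relation among
$x,t',\alpha,\beta$, which is small. In the one-variable function field
$E(\alpha,\beta)/E$, the functions $\alpha$ and $\beta$ have degrees
$a=\deg_\beta R$ and $b=\deg_\alpha R$, and $\delta(s)/\delta(t)=b/a$. Let $w$
be $\beta$ times the leading coefficient of $R$ in $\beta$. It satisfies a
small monic equation over $k[x,t',\alpha]$. Choose a small $e$ at least $a$
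times the total degree of this equation. Then the poles of $1,w,\dots,w^{a-1}$
are bounded by $e(\alpha)_\infty$.

For any small integer $B\ge1$ put $A=\lceil bB/a\rceil+e$. Let $L$ be the
$E$-span of the $\alpha^iw^j$ with $0\le i\le A$, $0\le j<a$. Both $L$ and
$\beta^BL$ lie in the Riemann--Roch space of
$(A+e)(\alpha)_\infty+B(\beta)_\infty$, whose dimension is at most
\[
a(A+e)+bB+a<2a(A+1)=2\dim L.
\]
Hence $f=\beta^Bg$ for some nonzero $f,g\in L$. As a congruence modulo $R$
this is a linear system of small size with small entries. So we may take the
coefficients of $f$ and $g$ to be small polynomials in $x,t'$. Then $f$ and
$g$ are nonzero on $\Gamma$.

Now count poles in the one-variable function field $k(X)/k(t')$. There
$\alpha$ and $\beta$ have degrees $D(t)$ and $D(s)$, and each $x_i$ has degree
at most $d(rq^{o(1)})^{n-1}=q^{n/2+o(1)}$ by B\'ezout's theorem. The poles of
$f$ and $g$ are bounded by $(A+e)(\alpha)_\infty$ plus a small multiple of
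$\sum(x_i)_\infty$. Therefore
\[
D(s)\le\Bigl(\frac ba+\frac{2e+1}{B}\Bigr)D(t)+q^{n/2+o(1)}.
\]
The corresponding inequality holds with $\alpha$ and $\beta$ interchanged. As
$B$ is arbitrary, (\ref{exchange}) follows.
\end{proof}

Propositions \ref{NM} and \ref{deltaM} together give the following.

\begin{theorem}\label{ratio}
Under Setting~{\rm\ref{setting}}, $q$ is a square and $N\approx W/\delta$,
where $\delta$ is the degree of $\gamma$.
\end{theorem}

\section{Linearization}\label{linear}
In this section we assume $\delta=1$. Then $y=Y(x,\omega)$ is a small rational
function of $x$ and the conormal direction
$\omega=(\Phi_{x_1}:\dots:\Phi_{x_{n+1}})\in\PP^n$. Put
$Z(x,\omega)=Z_{Y(x,\omega)}$. By the symmetry of $Z$, the map
\[
\lambda_y:Z_y\dashrightarrow\PP^n,\qquad
x\mapsto(\Phi_{y_1}:\dots:\Phi_{y_{n+1}})
\]
is birational for general $y$, with small inverse. By a \emph{line of $Z_y$}
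we mean the strict transform of a line of $\PP^n$.

\begin{lemma}\label{formal}
Let $\kappa\ge2$ be a small integer. At a general point $x\in\PP$ there are
local coordinates $u=(u_1,\dots,u_{n+1})$, agreeing to first order with the
affine coordinates centred at $x$, such that for general $\omega$ the
hypersurface $Z(x,\omega)$ is defined by $\omega\cdot u=0$ modulo
${\mathfrak m}_x^{\kappa+1}$.
\end{lemma}
\begin{proof}
Write $Z_y$ near $x$ as the graph of $x_{n+1}$ over $x_1,\dots,x_n$. Its
Taylor coefficients $f_\nu$, $1\le|\nu|\le\kappa$, are small functions on $Z$,
and hence small functions of $(x,\omega)$. For general $x\in X$, the
hypersurfaces $Z_{x^r}$ and $X$ agree modulo ${\mathfrak m}_x^r$ by
(\ref{factor}). So $f_\nu=D^\nu x_{n+1}$ on $\Gamma$. Write
$\omega_{n+1}^{2|\nu|}f_\nu=R'/R$ with coprime small bihomogeneous
polynomials. By (\ref{taylor}), $R_X$ divides $R'_X$. By
Lemma~\ref{gauss}(ii), $R$ does not involve $\omega$. Thus for general
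$x\in\PP$ the $f_\nu$ are regular on the whole chart $\omega_{n+1}\ne0$. The
same holds, with the coordinates permuted, on every chart $\omega_i\ne0$.

The truncated graphs over these charts are flat and agree generically. So they
glue to a subscheme of
$\PP^n\times\operatorname{Spec}({\mathcal O}_x/{\mathfrak m}_x^{\kappa+1})$.
Its ideal is an invertible sheaf on
$\PP^n\times\operatorname{Spec}({\mathcal O}_x/{\mathfrak m}_x^{\kappa})$
whose restriction to $\PP^n$ is the tautological bundle. Since
$H^1(\PP^n,{\mathcal O})=0$, this sheaf is the pull-back of
${\mathcal O}(-1)$. The ideal is therefore generated by a section
$\sum\omega_iu_i$ of
${\mathcal O}(1)\otimes{\mathfrak m}_x/{\mathfrak m}_x^{\kappa+1}$, which has
the stated linear part after scaling.
\end{proof}

We fix $\kappa=M^{n+1}+1$.

\begin{lemma}\label{lines}
Let $v$ be a general tangent vector at a general point $x\in\PP$. There is an
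irreducible curve $C(x,v)$, nonsingular at $x$ and tangent to $v$, which is a
line of $Z(x,\omega)$ for every general $\omega$ with $\omega\cdot v=0$. It
agrees with the arc $u=\tau v$ modulo $\tau^{\kappa+1}$.
\end{lemma}
\begin{proof}
By Lemma~\ref{formal}, the intersection of these hypersurfaces contains the
truncated arc. Its length exceeds $M^{n+1}$, so $x$ is not an isolated point
of the intersection, by B\'ezout's theorem. Since $n$ of the hypersurfaces are
transversal at $x$, the intersection is a nonsingular curve $C(x,v)$ near $x$.

For $x'\in C(x,v)$, differentiate $\Phi(x',Y(x,\omega))=0$ with respect to
$\omega$ in the $\PP^{n-1}$ defined by $\omega\cdot v=0$. Since $\gamma$ is
birational, $Y(x,\cdot)$ is generically an immersion. So
$\partial_y\Phi(x',y)$ annihilates a subspace of dimension $n-1$ that does not
depend on $x'$. Hence $\lambda_y$ maps $C(x,v)$ into a line.
\end{proof}

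\begin{definition}
A \emph{parametrization} of $Z$ is a pair of dominant separable rational maps
$\pi,\rho:\PP^{n+1}\dashrightarrow\PP$ such that $\Phi(\pi(u),\rho(w))=0$
whenever $u\cdot w=0$.
\end{definition}

For a parametrization, $\pi$ maps a general hyperplane $w^\perp$ onto a dense
subset of $Z_{\rho(w)}$. Hence
\begin{equation}\label{rho}
\rho(w)=Y\bigl(\pi(u),d\pi(T_uw^\perp)\bigr)
\end{equation}
for general $u\in w^\perp$, where a tangent hyperplane is identified with its
conormal direction. So $\pi$ determines $\rho$. By symmetry, $\rho$ determines
$\pi$.

\begin{proposition}\label{exist}
There is a parametrization $(\pi,\rho)$ with $\pi$ small.
\end{proposition}
\begin{proof}
Fix a general point $o\in\PP$ with the coordinates $u$ of Lemma~\ref{formal}.
Regard $V=T_o\PP$ as an affine chart of $\PP^{n+1}$. For general $\omega$,
compose $\lambda_{Y(o,\omega)}^{-1}$ with a projective isomorphism to obtain a
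birational map $\pi_\omega$ from the hyperplane $\omega^\perp\subset V$ to
$Z(o,\omega)$ such that
\[
u(\pi_\omega(v))=v+Q(v)+\cdots,
\]
with $Q$ quadratic. It maps a general line $kv$ to $C(o,v)$, so $Q(v)$ is
proportional to $v$ by Lemma~\ref{lines}. Thus $Q(v)=\ell(v)v$ with $\ell$
linear. After composing with $v\mapsto v/(1+\ell(v))$ we have $Q=0$. With this
normalization $\pi_\omega$ is unique and depends rationally on $\omega$.

A birational parametrization of $C(o,v)$ by $\PP^1$ is determined by its
$2$-jet at $o$. Hence $\pi_\omega(v)$ is the same for all general $\omega$
with $\omega\cdot v=0$. The $\pi_\omega$ are therefore the restrictions of one
rational map $\pi:V\dashrightarrow\PP$. It is given by forms of the same
degree as $\pi_\omega$, because a general hyperplane through $0$ contains no
component of codimension $2$ of its base locus. So $\pi$ is small. It is
dominant and separable because $\pi(\tau v)=o+\tau v+O(\tau^2)$ for generic
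$v$.

Let $a\in V$ be general, and let $l$ be a general line through $a$. Put
$x=\pi(a)$, and let $v$ span $d\pi(T_al)$. Since $n\ge2$, we can view $l$ as a
general line in a general $\omega^\perp$. So $\pi(l)$ is a general line of
$Z_y$, where $y=Y(o,\omega)$, and $x$ is a general point of it. As $y$ is
general, Lemma~\ref{lines} applies at $x$ and shows that this line is
$C(x,v)$.

A general hyperplane $\Pi$ through $a$ is swept out by such lines. Hence
$\pi(\Pi)$ is dense in $Z_{y'}$, where $y'=Y(x,d\pi(T_a\Pi))$. The point $y'$
is recovered by $Y$ from the tangent hyperplane at a general point of
$Z_{y'}$, so it depends only on $\Pi$. Call it $\rho(\Pi)$. The map
$(a,\Pi)\mapsto(x,y')\in Z$ is generically \'etale, and the second projection
of $Z$ is generically smooth. So $\rho$ is dominant and separable.
\end{proof}

\begin{proposition}\label{rigid}
If $(\pi_1,\rho_1)$ and $(\pi_2,\rho_2)$ are parametrizations, then
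$\pi_1=\pi_2\circ A$ for a projective transformation $A$. Moreover $\pi_1$ is
a Galois cover whose group is contained in $PGL_{n+2}(k)$.
\end{proposition}
\begin{proof}
Restrict to a dense open subset of $\PP$ over which both $\pi_i$ are finite
and \'etale. For both assertions it suffices to show that every component $T$
of the fibre product is the graph of a projective transformation.

Take a general $(a_1,a_2)\in T$ over $x$, and a general $\omega$. Let $\Pi_i$
be the hyperplane through $a_i$ that corresponds to $\omega$ under $d\pi_i$.
By (\ref{rho}), $\pi_i$ maps $\Pi_i$ to $Z(x,\omega)$. As $\Pi_i$ contains no
other point of $\pi_i^{-1}(x)$, this map is an isomorphism near $a_i$. So $T$
contains a hypersurface that maps birationally to both $\Pi_1$ and $\Pi_2$.

By Bertini's theorem \cite[Th\'eor\`eme 6.3]{jou}, the inverse image of
$\Pi_i$ in $T$ is irreducible, so it is this hypersurface. Hence both
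projections of $T$ have degree $1$. Thus $T$ is the graph of a birational map
under which the strict transform of a general hyperplane is a hyperplane. Such
a map is linear.
\end{proof}

\section{Classification}\label{unique}
\subsection{The case $\delta=1$}
We keep the assumption $\delta=1$ and return to coordinates over $\FF_q$ on
$\PP$. Let $(\pi,\rho)$ be as in Proposition~\ref{exist}, with Galois group
$G$. Write $\pi=(\pi_0:\dots:\pi_{n+1})$ with coprime forms of small degree
$m$.

\begin{lemma}\label{hermitian}
After a linear change of coordinates in its source, $\pi$ is defined over
$\FF_q$ and maps $H=\{h=0\}$ dominantly to $X$.
\end{lemma}
\begin{proof}
By Proposition~\ref{Z}(ii), $(\rho^{(r)},\pi^{(r)})$ is a parametrization too.
So $\rho^{(r)}=\pi\circ A$ by Proposition~\ref{rigid}, and
$\Phi(\pi(u),\pi^{(r)}(w))$ has a nondegenerate bilinear factor. The group
$G\times G^{(r)}$ acts transitively on those components of this divisor that
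dominate both factors. Hence
\[
\Phi(\pi(u),\pi^{(r)}(w))=E_1(u)E_2(w)\prod_i{}^tuA_iw,
\]
with $E_1,E_2$ small and the $A_i$ invertible.

In affine coordinates, each of $u_1,\dots,u_{n+1},1/\pi_0$ satisfies a small
equation over $k[x]$. So $k[u,1/\pi_0]$ is integral over $k[x]$ after a small
polynomial is inverted, and this polynomial is nonzero on $X$. Consequently
some irreducible hypersurface $H$ is mapped dominantly to $X$. It is not
small, because $d\le m^n\deg H$. Putting $w=u^r$ above, we see that $H$ lies
in one of the hypersurfaces ${}^tuA_iu^r=0$. By Lang's theorem we may assume
that this $A_i$ is the identity. Then $H=\{h=0\}$, and $(\pi,\pi^{(r)})$ is a
parametrization.

By symmetry, so is $(\pi^{(q)},\pi^{(r)})$. The second member determines the
first, so $\pi^{(q)}=\pi$.
\end{proof}

\begin{lemma}\label{finite}
The map $\pi$ is a finite morphism, $md=r+1$, and $F\circ\pi$ is a constant
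multiple of $h$.
\end{lemma}
\begin{proof}
Write $F\circ\pi=hE$. The Jacobian of $\pi$ in affine coordinates is small and
nonzero, so $\pi$ is \'etale at a general $u\in H$. The tangent hyperplane of
$H$ at $u$ has coordinates $u^r$. Therefore the composite of $\pi|_H$ with the
Gauss map of $X$ is given by forms of degree at most $r+q^{o(1)}$.

The Gauss map of $X$ is a morphism defined by ${\mathcal O}(d-1)$. On a
general plane section of $H$, the fixed divisor of the $\pi_i$ has degree at
most $m^2$. Comparing degrees on this curve gives
\[
(d-1)\bigl(m(r+1)-m^2\bigr)\le(r+1)(r+q^{o(1)}).
\]
Hence $\deg E=md-(r+1)$ is small.

At a common zero of the $\pi_i$, the form $F\circ\pi$ would have multiplicity
at least $d$, whereas $hE$ has multiplicity at most $1+\deg E$. So there is no
common zero, and $\pi$ is finite. If $E$ were not constant, $\pi$ would map
the small hypersurface $E=0$ onto $X$, which is impossible.
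\end{proof}

\begin{theorem}\label{classify}
Under Setting~{\rm\ref{setting}}, if $\delta=1$ then $X$ is projectively
equivalent over $\FF_q$ to a hypersurface {\rm(\ref{list})}, and $X$
determines the groups that occur.
\end{theorem}
\begin{proof}
The group $G$ has order $\deg\pi=m^{n+1}$. Each of its elements has exactly
$m$ lifts to $GL_{n+2}(k)$ that fix all $\pi_i$. The lifts form a group
$\tilde G$ of order $m^{n+2}=[k(u):k(\pi_0,\dots,\pi_{n+1})]$. As $k[u]$ is
finite over the normal ring $k[\pi_0,\dots,\pi_{n+1}]$, this ring is the ring
of invariants of $\tilde G$. The order is prime to $p$ since $m$ divides
$r+1$. Hence $\tilde G$ is a reflection group \cite[Ch.~V, \S5]{bou}, and all
its degrees are $m$. It fixes $F\circ\pi$, so it lies in $U_{n+2}(r)$.

If $m=1$, then $X$ is Hermitian. Otherwise decompose $\tilde G$ into
irreducible reflection groups. The corresponding subspaces are spanned by
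roots, so they are defined over $\FF_q$. They are mutually orthogonal, because
the hyperplane fixed by a unitary reflection is orthogonal to its root. By the
table of degrees in \cite{st}, an irreducible reflection group with all
degrees $m$ is cyclic of rank $1$ or is in (\ref{groups}). Choose orthonormal
bases of the subspaces, and basic invariants over $\FF_q$ of the factors.
These invariants and the $\pi_i$ are two $\FF_q$-bases of the same space. By
Lemmas \ref{realize} and \ref{finite}, the change of basis turns $F=0$ into
(\ref{list}).

Suppose that $X$ has a second such equation, with finite map $\pi'$ as in the
proof of Proposition~\ref{maximal}. The image of $\{u\cdot w=0\}$ under
$\pi'\times\pi'^{(r)}$ is a small hypersurface containing $\Gamma$, so it is
$Z$. Thus $(\pi',\pi'^{(r)})$ is a parametrization. By
Proposition~\ref{rigid} the two reflection groups are conjugate.
\end{proof}

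\subsection{Proofs of Theorems \ref{main1} and \ref{main2}}
We claim that there are $c>0$ and $q_0$ for which the following holds. If
$q\ge q_0$, $d\ge q^{1/2-c}$ and $N>q^{-c}W$, then $q$ is a square and there
is a positive integer $\delta$ with $|N/W-1/\delta|\le q^{-c}$, such that the
conclusion of Theorem~\ref{classify} holds in case $\delta=1$.

Otherwise choose a counterexample for each pair $(c,q_0)=(1/j,j)$. Along this
sequence $W\approx d^{n+1}q^{n/2}$, and $q^{-1/j}W<N\le d(q+1)^n$. Hence we
are in Setting~\ref{setting}. Passing to a subsequence, we may assume that
$\deg\gamma$ is always $1$ or never $1$. Since $q^{1/j}$ is small, Theorems
\ref{ratio} and \ref{classify} show that the late terms are not
counterexamples. This proves the claim.

Enlarge $q_0$ so that $q_0^{-c}<\frac12$. Theorem~\ref{main2} follows from the
claim and Propositions \ref{maximal} and \ref{limits}. In Theorem~\ref{main1},
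(i) clearly implies (ii). Condition (ii) forces $\delta=1$, which gives (iii)
and the uniqueness. Finally (iii) implies (i) by Proposition~\ref{maximal}.
\qed

\end{document}
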